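\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\hh}{\mathsf{H}}
\newcommand{\hb}{\overline{\mathsf{H}}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\WW}{\widehat{W}}
\newcommand{\GG}{\mathbf{\Gamma}}
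\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\U}{\Upsilon}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Morita classification of symplectic reflection algebras
for wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the symplectic reflection algebras of the wreath product
$S_n\ltimes\Gamma^n$ up to Morita equivalence, for every nontrivial
finite group $\Gamma\subset SL_2(\C)$ and all parameters with
$t\neq 0$. The Morita classes in an orbit of the extended affine Weyl
group are indexed by the chambers of an explicit finite hyperplane
arrangement, modulo a stabilizer. The main step is a purity theorem
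for shift bimodules.
\end{abstract}

\maketitle

\section{\bf Introduction}

Etingof and Ginzburg \cite{EG} attached a family of symplectic
reflection algebras $\hh_{t,k,c}(\GG_n)$ to the wreath product
$\GG_n=S_n\ltimes\Gamma^n$, where $\Gamma\subset SL_2(\C)$ is finite.
In \cite{Ga}, Gan extended the reflection functors of Crawley-Boevey
and Holland \cite{CBH} to these algebras, with the aim of classifying
them up to Morita equivalence. His functors are equivalences away from
certain hyperplanes, and they leave $k$ unchanged. In this paper we
carry out the classification for all $n\geq 2$, all
$\Gamma\neq\{1\}$, and all parameters with $t\neq 0$.

The answer is Theorem \ref{main}. Once $t$ is normalized, the
parameters form an affine space $\p$. It has a base point $o$, at which
the algebra is the smash product of a Weyl algebra with $\GG_n$. An
extended affine Weyl group $\WW$ acts on $\p$ and permutes an explicit
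family of real hyperplanes, called singular. We prove that the
algebras with parameters $u$ and $u'$ are Morita equivalent if and
only if $u'=w(u)$ for some $w\in\WW$ such that no singular hyperplane
through $u$ separates $o$ from $w^{-1}(o)$. In particular, the
classification is not given by orbits alone.

Let us recall what was known. For $n=1$, the problem was solved by
Hodges \cite{Ho} when $|\Gamma|=2$, and by Tikaradze \cite{Ti} in
general; there the Morita classes are the orbits. For
$\Gamma=\{1\}$, it was solved at transcendental parameters in
\cite{BEG2}, and at some rational ones in \cite{Ti}. Shift functors,
which move $k$, were constructed in \cite{BEG1} and \cite{EGGO}. They
pass through the spherical subalgebra, and so give no equivalence at
aspherical parameters. Parameters with integral difference always give
derived equivalent algebras, by \cite{GL} and \cite{Lo4}. For cyclic
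$\Gamma$, such derived equivalences can be studied through category
$\OO$, as in \cite{GL} and \cite{Lo5}. That tool does not exist in
types D and E, and we do not use it.

Our main new ingredient is a purity theorem (Proposition
\ref{purity}): the set of parameters at which a shift bimodule fails
to be invertible is a union of hyperplanes. The proof plays a
cohomological estimate on one resolution of $\C^{2n}/\GG_n$ against
the same estimate on the opposite resolution. Purity reduces the
construction of equivalences at arbitrary parameters to generic points
of hyperplanes, where the functors of \cite{Ga} and \cite{EGGO} can be
used.

The other ingredient is a rigidity statement (Proposition
\ref{rigid}), which compares an arbitrary Morita equivalence with a
shift bimodule. We prove it by reduction modulo $p$. The idea goes
back to \cite{BKK}, and we follow \cite{Ti} in transporting the
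problem to the Weyl algebra and lifting automorphisms of the center.
For $n\geq 2$ the transport is only a derived equivalence, so further
arguments are needed. We do not treat the case $t=0$.

The plan of the paper is the following. Section 2 contains the
statement of the classification, the construction of the shift
bimodules, and the statements of the auxiliary results. The lemmas are
proved in Section 3, purity in Section 4, and rigidity in Section 5.
In Section 6 we deduce the classification and give examples.

\section{\bf Construction of the shift bimodules}

\subsection{}
Let $L$ be a complex plane with symplectic form $\omega$ and
symplectic basis $x,y$. Fix a finite subgroup $\Gamma\neq\{1\}$ of
$Sp(L)$ and an integer $n\geq2$. Put $G:=\GG_n$ and $V:=L^{\oplus n}$;
we identify $V$ with $V^*$. For $t,k\in\C$ and a central element
$c=\sum_{\g\neq1}c_\g\g$ of $\C[\Gamma]$, the algebra
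$\hh_{t,k,c}(G)$ is the quotient of $TV\rtimes G$ by the relations
\begin{align*}
[x_\ell,y_\ell]&=t+\frac k2\sum_{m\neq\ell}\sum_{\g\in\Gamma}
s_{\ell m}\g_\ell\g_m^{-1}+\sum_{\g\neq1}c_\g\g_\ell,\\
[a_\ell,b_m]&=-\frac k2\sum_{\g\in\Gamma}\omega(\g a,b)\,
s_{\ell m}\g_\ell\g_m^{-1}\qquad(a,b\in L,\ \ell\neq m).
\end{align*}
Rescaling $(t,k,c)$ does not change the algebra, so we take
$t=1/|\Gamma|$. All equivalences of categories are $\C$-linear.

Write $K(\cdot)$ for the representation ring of a finite group. Let
$Q$ be the McKay quiver of $\Gamma$, with vertex set $I$. Then
$K(\Gamma)=\Z^I$, with basis $\epsilon_i$ and symmetric Cartan form
$(\,,\,)$, and the regular representation is the minimal imaginary
root $\delta$. Let $W$ be the Weyl group of $Q$. Let $\la_i$ be the
trace of $t+c$ on the $i$-th irreducible representation, and let
$\nu:=k|\Gamma|/2$. The space of parameters is
$$\p:=\{u=(\la,\nu)\in\C^I\times\C\mid\la\cdot\delta=1\}.$$
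We write $\hh_u$ for the algebra with parameter $u$, and $\hh_\p$ for
the universal algebra over $\C[\p]$. The point $k=c=0$ is
$o:=(\delta/|\Gamma|,0)$. The averaging idempotent of $G$ is $e$.

By \cite{GG}, $\hh_u$ is Morita equivalent to the algebra
$\A_{n,\la,\nu}$ studied in \cite{Ga}, and this holds over $\C[\p]$.
We have $\A_{n,\la,0}=\Pi_\la^{\ot n}\rtimes S_n$, where $\Pi_\la$ is
the deformed preprojective algebra. The reflection functor $F_i$ is an
equivalence from parameter $(\la,\nu)$ to $(s_i\la,\nu)$ over any
localization of $\C[\p]$ in which the elements $\la_i+m\nu$ with
$m\in\Z$, $|m|\leq n-1$, are invertible \cite[Theorem 5.1 and
\S5.4]{Ga}. It preserves finite dimensionality.

\subsection{}
Up to conjugacy, the minimal nontrivial stabilizers of vectors in $V$
are $G_1:=\Gamma$ and $G_2:=S_2$. Both are Kleinian groups. So
$K(G_b)$, for $b=1,2$, has a Cartan form and an imaginary root
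$\delta_b$. Put
$$\la^1(u):=\la,\qquad \la^2(u):=(\tfrac12+\nu,\tfrac12-\nu),$$
where the first coordinate of $\la^2$ belongs to the trivial
character. Restricting $u$ to $G_b$ gives a rank one symplectic
reflection algebra, which is Morita equivalent to $\Pi_{\la^b(u)}$.

Let $W_b$ be the group of automorphisms of $K(G_b)$ which preserve the
form and $\delta_b$. It is the semidirect product of the affine Weyl
group and the group of graph automorphisms. It acts on $\la^b$ by
$(w\la^b)\cdot\al=\la^b\cdot w^{-1}\al$. Thus $W_2$ consists of the
maps $\nu\mapsto\pm\nu+j$ with $j\in\Z$. Let
$$\WW:=W_1\times W_2,$$
except that if $n=|\Gamma|=2$ we also adjoin the involution $\iota$
which exchanges $K(G_1)$ and $K(G_2)$. In that case $G$ is the Weyl
group of type $\mathrm B_2$, and $\iota$ comes from its outer
automorphism. The group $\WW$ acts faithfully on $\p$.

Let $\Xi:=\{(\chi,j)\in\Z^I\times\Z\mid\chi\cdot\delta=0\}$. For
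$\xi=(\chi,j)\in\Xi$, put $\xi^1:=\chi$ and $\xi^2:=(j,-j)$. The
translation $t_\xi:u\mapsto u+\xi$ lies in $\WW$, and acts on $K(G_b)$
by $\al\mapsto\al-(\xi^b\cdot\al)\delta_b$. Let $\Omega\subset\WW$ be
generated by the graph automorphisms of $Q$, the map
$\nu\mapsto-\nu$, and $\iota$ when it is present. Then $\Omega$ fixes
$o$, and every element of $\WW$ has the form $t_\xi gw$ with
$g\in\Omega$ and $w\in W$.

\begin{definition}
The singular hyperplanes in $\p$ are:
\begin{itemize}
\item $\U_{\al,m}:\ \la\cdot\al+m\nu=0$, where $\al$ is a positive
real root of $Q$, and $m$ is an integer with $|m|\leq n-1$;
\item $\U_{a/b}:\ \nu=a/b$, where $a,b$ are coprime integers and
$2\leq b\leq n$.
\end{itemize}
An element $w\in\WW$ is admissible at $u\in\p$ if no singular
hyperplane containing $u$ separates the real points $o$ and
$w^{-1}(o)$.
\end{definition}

These are the hyperplanes of \cite[\S5.1]{Et}. They are permuted by
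$\WW$, none contains $o$, and only finitely many pass through a given
point. If $w$ is admissible at $u$ and $w'$ is admissible at $w(u)$,
then $w'w$ is admissible at $u$ and $w^{-1}$ is admissible at $w(u)$.

\begin{theorem}\label{main}
Let $u,u'\in\p$. The algebras $\hh_u$ and $\hh_{u'}$ are Morita
equivalent if and only if $u'=w(u)$ for some $w\in\WW$ which is
admissible at $u$.
\end{theorem}

The proof will be completed in Section 6.

\subsection{}
Filter $\hh_u$ and $\hh_\p$ by putting $V$ in degree $1$, and $G$ and
$\C[\p]$ in degree $0$. Then $\gr\hh_u=\hb:=SV\rtimes G$. So $\hh_u$
is noetherian of finite global dimension, and $K_0(\hh_u)=K(G)$ by
Quillen's theorem. A \emph{very general} point of a variety is a point
outside a suitable countable union of proper subvarieties.

For $v\in V$, the stabilizer $G_v$ is conjugate to a product
$\GG_q\times S_{n_1}\times\cdots\times S_{n_l}$. Let $V_v$ be the
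symplectic complement of $V^{G_v}$. The \emph{slice algebra} at $v$ is
the symplectic reflection algebra of $(G_v,V_v)$ with the restricted
parameter. It is the tensor product of the algebra of $\GG_q$ and of
rational Cherednik algebras of type A with parameter $\nu$.

We use Harish-Chandra bimodules in the sense of \cite[\S3]{Lo1}. Such
a bimodule $E$ has a filtration for which $\gr E$ is finitely
generated over $(SV)^G$, with the same action on both sides. The
support of $\gr E$ is a union of subspaces $V^{G_v}$. We need two
results from \cite[\S\S1.2, 1.3, 3]{Lo1}.
\begin{itemize}
\item[(L1)] There is an exact functor $E\mapsto E_\dagger$ to
Harish-Chandra bimodules over the slice algebras at $v$. For suitable
filtrations, the completion of $\gr E$ along $Gv$ corresponds to the
completion of $S(V^{G_v})\ot\gr E_\dagger$ at $0$, under the Morita
equivalence given by induction from $G_v$ to $G$.
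\item[(L2)] The algebra $\hh_u$ fails to be simple if and only if some
slice algebra with $G_v\neq\{1\}$ has a nonzero finite dimensional
module.
\end{itemize}

The next two lemmas will be proved in Section 3. The first one can
also be extracted from \cite{BL}.

\begin{lemma}\label{singular}
{\rm (i)} Fix $\nu$ and $q\geq1$. For very general $\la$, the algebra
of $\GG_q$ has no nonzero finite dimensional module.

{\rm (ii)} Let $\U\subset\p$ be an irreducible closed subvariety of
codimension at most $1$. If $\U$ is a singular hyperplane, then
$\hh_u$ is not simple for very general $u\in\U$. Otherwise, $\hh_u$ is
simple for very general $u\in\U$.
\end{lemma}

\begin{lemma}\label{class}
A nonzero Harish-Chandra bimodule, regarded as a left $\hh_u$-module,
has nonzero class in $K_0(\hh_u)$.
\end{lemma}

\subsection{}
We recall some geometry. Consider the Nakajima variety $X$ of $Q$ with
dimension vector $n\delta$, one dimensional framing at the extending
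vertex, and a generic stability condition. It is a projective
symplectic resolution of $V/G$, and the map $X\to V/G$ is semismall.
Its line bundles $\OO(\xi)$ are indexed by $\xi\in\Xi$; see
\cite[\S2.2]{Lo4}. We call $\xi$ \emph{regular} if $\OO(\xi)$ is ample
for some choice of stability condition. This excludes finitely many
hyperplanes. The following facts hold for each $X$.
\begin{itemize}
\item[(X1)] There is a sheaf $\D$ of filtered $\C[\p]$-algebras,
quantizing the universal deformation of $X$, with
$\Gamma(\D)=e\hh_\p e$ (\cite{EGGO}, \cite{Lo2}). Each $\OO(\xi)$
quantizes to a $\D$-bimodule $\D_\xi$, whose left parameter is its
right parameter plus $\xi$. The bimodule $\Gamma(\D_\xi)$ is
independent of the stability condition \cite[Proposition 5.5]{BL}.
\item[(X2)] There is a Procesi bundle $\PP$ on $X$. That is,
$\End\PP=\hb$, $e\PP=\OO$, and both $\PP$ and $\PP^*$ are tilting
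generators \cite{BK}. It quantizes to a right $\D$-module
$\widetilde\PP$. One can choose $\PP$ so that
$\End\widetilde\PP=\hh_\p$, compatibly with the identification in (X1)
\cite[Theorem 1.1 and \S2]{Lo3}.
\end{itemize}

For regular $\xi$, take the variety $X$ on which $\OO(\xi)$ is ample,
and define
$$B_\xi:=\Gamma\big(\widetilde\PP\ot_\D\D_\xi\ot_\D\widetilde\PP^*\big),
\qquad \Bb_\xi:=\Gamma\big(X,\PP\ot\OO(\xi)\ot\PP^*\big).$$
We call $\xi$ \emph{large} if $\PP\ot\OO(\xi)\ot\PP^*$ has no higher
cohomology, and the same holds for $-\xi$ on its own resolution. If
$\xi_0$ is regular and $\xi_1\in\Xi$, then $r\xi_0+\xi_1$ is large for
$r\gg0$, by Serre vanishing.

Let $\xi$ be large. By the vanishing of cohomology, $B_\xi$ is free
over $\C[\p]$, and has a filtration with $\gr B_\xi=\Bb_\xi\ot\C[\p]$.
Its specialization $B_{\xi,u}$ is a Harish-Chandra
$(\hh_{u+\xi},\hh_u)$-bimodule with $\gr B_{\xi,u}=\Bb_\xi$. We call
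it a \emph{shift bimodule}. Note that $\Bb_\xi$ is torsion free over
$(SV)^G$, and is an invertible bimodule over the smooth locus of
$V/G$. Unless we say otherwise, $\Hom$ and $\Ext$ of a bimodule refer
to its right module structure. The bimodules
$\Ext^j(B_{\xi,u},\hh_u)$ are Harish-Chandra, and their associated
graded modules are subquotients of $\Ext^j(\Bb_\xi,\hb)$.

An $(\hh_{u'},\hh_u)$-bimodule $P$ is \emph{tilting} if it is finitely
generated on both sides and $P\ot^L-$ is a derived equivalence. For
each irreducible $G$-module $\tau$, choose a primitive idempotent
$e_\tau$ of the group algebra. Expressing the classes of the right
modules $e_\tau P$ through those of the $e_{\tau'}\hh_u$, we obtain a
matrix $[P]\in GL(K(G))$. If $M$ is a finite dimensional module with
class $[M]\in K(G)$, then $[P\ot^LM]=[P][M]$. The induction maps
$\Ind:K(G_b)\to K(G)$ are injective, and their images span different
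subspaces.

\begin{lemma}\label{shift}
Let $\xi$ be large and $u\in\p$.

{\rm (i)} The bimodule $B_{\xi,u}$ is tilting. For either module
structure on $\Bb_\xi$, the support of $\Ext^j(\Bb_\xi,\hb)$ has
codimension at least $2j$.

{\rm (ii)} The bimodule $B_{\xi,u}$ is invertible if and only if it is
projective as a right module. This is the case if $\hh_u$ is simple.

{\rm (iii)} We have $\Hom(B_\xi,\hh_\p)\cong B_{-\xi}$.

{\rm (iv)} We have $[B_{\xi,u}]\Ind\al=\Ind t_\xi\al$ for all
$\al\in K(G_b)$, $b=1,2$.
\end{lemma}

Lemma \ref{shift} will be proved in Section 3. The following two
propositions will be proved in Sections 4 and 5.

\begin{proposition}\label{purity}
Let $\xi$ be large. The set $\Sigma_\xi$ of all $u\in\p$ for which
$B_{\xi,u}$ is not invertible is a finite union of singular
hyperplanes.
\end{proposition}

\begin{proposition}\label{rigid}
Let $P$ be an invertible $(\hh_{u'},\hh_u)$-bimodule.

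{\rm (i)} There is a unique $w\in\WW$ such that
$[P]\Ind\al=\Ind w\al$ for all $\al\in K(G_b)$, $b=1,2$. It satisfies
$w(u)=u'$.

{\rm (ii)} If $w=t_\xi$ with $\xi$ large, then $B_{\xi,u}$ is
invertible.
\end{proposition}

\section{\bf Proofs of lemmas}

We begin with a standard trace identity. Let $M$ be a finite
dimensional module over a symplectic reflection algebra of a pair
$(G',V')$, with relations
$[a,b]=t\omega(a,b)+\sum_sc_s\omega_s(a,b)s$ and $t\neq0$. If
$g\in G'$ fixes $a,b\in V'$ and $\omega(a,b)=1$, then
$\tr_M(g[a,b])=0$. That is,
\begin{equation}\label{trace}
t\tr_M(g)+\sum_sc_s\,\omega_s(a,b)\tr_M(gs)=0.
\end{equation}
If $\omega_s(a,b)\neq0$, the image of $s-1$ is not contained in that
of $g-1$. These images are subspaces for a $G'$-invariant quaternionic
structure, and the first is a quaternionic line. So they meet in $0$,
and $gs$ has a smaller fixed space than $g$. Taking an element of
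nonzero trace with the smallest fixed space, we get:
\begin{equation}\label{elliptic}
\text{if $M\neq0$, then $\tr_M(g)\neq0$ for some $g$ which fixes no
nonzero vector.}
\end{equation}

\medskip
{\bf Proof of Lemma \ref{singular}}:

(i) There are only countably many finite dimensional $\GG_q$-modules.
If the claim fails, one of them, $M\neq0$, extends to the algebra for
a Zariski dense set of $\la$. Then (\ref{trace}) holds identically in
$c$.

Let $h\in\GG_q$ fix no nonzero vector, so that all its cycle products
are nontrivial. Write $h=g\g_\ell$, where $\g\neq1$ and $g$ has
trivial product along the cycle containing $\ell$. Take $a,b$ fixed by
$g$ and supported on that cycle. The coefficient of $c_\g$ in
(\ref{trace}) is then a positive multiple of $\tr_M(h)$. So
$\tr_M(h)=0$ for all such $h$, contradicting (\ref{elliptic}).

(ii) We use (L2). The Cherednik algebra of $S_b$, $b\geq2$, has a
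nonzero finite dimensional module exactly when $\nu=a/b$ with $a$
prime to $b$ \cite{BEG3}. This accounts for the hyperplanes
$\U_{a/b}$. It remains to consider the factors $\GG_q$ with
$1\leq q\leq n$.

We make two observations. First, let $\al$ be a positive real root
which is not simple, and let $m\in\C$. At a very general point of the
hyperplane $\la\cdot\al+m\nu=0$, all the functors $F_i$ are
equivalences. So the existence of finite dimensional modules at such a
point can be reduced, by induction on the height, to the case
$\al=\epsilon_i$. Second, an $\A_{q,\la,\nu}$-module concentrated at
the vertex $(i,\ldots,i)$ is the same as an $S_q$-module on which
\begin{equation}\label{vertex}
\la_i+\nu(s_{12}+\cdots+s_{1q})=0.
\end{equation}
Taking $q=|m|+1$ and the trivial or sign representation, we see that
$\hh_u$ is not simple at a very general point of $\U_{\al,m}$.

Conversely, suppose a $\GG_q$-module $M\neq0$ extends to the algebra
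for a Zariski dense set of $u\in\U$. By \cite[Proposition 2.4]{Et},
the set of $u$ for which a given module extends is closed. So $M$
extends for all $u\in\U$. The equation $\tr_M[x_1,y_1]=0$ is affine
linear in $u$ and fails at $o$. Hence $\U$ is a hyperplane, and by (i)
it is not of the form $\nu=\mathrm{const}$.

Thus $\U$ meets $\{\nu=0\}$ in a hyperplane, along which $\Pi_\la$ has
finite dimensional modules. By \cite{CBH}, this hyperplane is
$\la\cdot\al=0$ for a positive real root $\al$. So $\U$ is given by
$\la\cdot\al+m\nu=0$ for some $m\in\C$, and we may assume
$\al=\epsilon_i$. At a very general point of $\U\cap\{\nu=0\}$, all
finite dimensional $\Pi_\la$-modules are concentrated at $i$.
Therefore $M$ is concentrated at $(i,\ldots,i)$. By (\ref{vertex}),
$m$ is an eigenvalue of $s_{12}+\cdots+s_{1q}$. So $m$ is an integer
and $|m|\leq q-1$. \qed

\medskip
{\bf Proof of Lemma \ref{class}}:

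Let $E$ be the bimodule, and $M:=\gr E$. The character of the class of
$E$ at $g\in G$ is the value at $z=1$ of the polynomial
$$\det(1-zg\mid V)\sum_iz^i\tr(g\mid M_i).$$
Choose $v$ so that $V^{G_v}$ is an irreducible component of the
support of $M$. By (L1), $E_\dagger$ is nonzero and finite
dimensional. By (\ref{elliptic}), there is $g\in G_v$ with
$V^g=V^{G_v}$ and $\tr(g\mid E_\dagger)\neq0$.

For any finitely generated graded $SV\rtimes\langle g\rangle$-module,
the order of the pole of the series above at $z=1$ is at most the
dimension of the intersection of the support with $V^g$. So only the
localization of $M$ at the generic point of $V^g$ contributes to the
value at $z=1$. This localization has finite length. By (L1), its
class in $K(G_v)$ is a positive multiple of that of $E_\dagger$. Hence
the value is a positive multiple of
$\det(1-g\mid V_v)\tr(g\mid E_\dagger)\neq0$. \qed

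\medskip
{\bf Proof of Lemma \ref{shift}}:

Write $B:=B_{\xi,u}$ and $\Bb:=\Bb_\xi$.

(i) The equivalence $R\Hom(\PP,-)$ takes $\PP\ot\OO(\xi)$ to the right
module $\Bb$. Hence $R\End(\Bb)=\hb$, and
$$\Ext^j(\Bb,\hb)=H^j\big(X,\PP\ot\OO(-\xi)\ot\PP^*\big).$$
The last module is supported where the fibers of $X\to V/G$ have
dimension at least $j$. By semismallness, this locus has codimension
at least $2j$. For the left module structure, use $\PP^*$.

Passing from graded to filtered modules, we get $R\End(B)=\hh_{u+\xi}$
for the right module $B$, and the analogous equality for the left
module. Since $B$ is perfect on both sides, its two derived duals are
a right inverse and a left inverse of $B$. So $B$ is tilting.

(ii) If $B$ is projective, its derived inverse $R\Hom(B,\hh_u)$ is a
bimodule, so $B$ is invertible. The converse is clear. For $j>0$, the
bimodule $\Ext^j(B,\hh_u)$ is finitely generated on both sides, and
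has Gelfand--Kirillov dimension less than $2n$ by (i). Its annihilator
in $\hh_u$ is therefore nonzero. If $\hh_u$ is simple, the bimodule
vanishes.

(iii) Let $B_\xi^*:=\Hom(B_\xi,\hh_\p)$, and let $\K:=\C(\p)$. By
Lemma \ref{singular}(ii), $\hh_\p\ot\K$ is simple. So it is Morita
equivalent to its spherical subalgebra. By (ii), $B_{-\xi}\ot\K$ and
$B_\xi^*\ot\K$ are invertible bimodules, hence simple. We have
$eB_{\pm\xi}e=\Gamma(\D_{\pm\xi})$, and by (X1) both can be computed
on the same $X$. The multiplication
$\Gamma(\D_{-\xi})\ot\Gamma(\D_\xi)\to e\hh_\p e$ is nonzero. It
therefore gives an isomorphism
$\varphi:B_{-\xi}\ot\K\to B_\xi^*\ot\K$. Since $\hh_\p$ is free over
the factorial ring $\C[\p]$, we can rescale $\varphi$ so that it maps
$B_{-\xi}$ into $B^*_\xi$ and is not divisible by any irreducible
polynomial $f$.

Let $F$ be the function field of $\{f=0\}$. Then $\varphi$ induces a
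nonzero map $B_{-\xi}\ot F\to\Hom(B_\xi\ot F,\hh_\p\ot F)$. We claim
that it is injective. Indeed, $\Bb_{-\xi}$ is torsion free, and is a
simple bimodule at the generic point of $V/G$. So every proper
quotient bimodule of $B_{-\xi}\ot F$ has Gelfand--Kirillov dimension
less than $2n$ over $F$. Such a nonzero module does not embed in a
free module, which proves the claim.

It follows that the cokernel of $\varphi$, localized at $(f)$, has no
$f$-torsion. As it is a torsion module, it is zero. Finally,
$B_{-\xi}$ is free over $\C[\p]$, so it is the intersection of its
localizations at the primes $(f)$. Thus $\varphi(B_{-\xi})=B_\xi^*$.

(iv) The matrix $[B]$ can be computed from $\Bb$, so it is independent
of $u$. It fixes the regular representation, which is the class of the
simple $\hb$-module supported on a free orbit. Take $v$ with
$G_v=G_b$, and apply $\Bb\ot^L-$ to the simple $\hb$-modules supported
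on $Gv$. By (L1), we get $[B]\Ind\al=\Ind\theta\al$, where $\theta$ is
the matrix of $B_\dagger$. So $\theta$ is independent of $u$, and
$\theta\delta_b=\delta_b$.

Let $\al\in K(G_b)$ be a positive real root, and let $u$ be very
general subject to $\la^b\cdot\al=0$. By \cite{CBH}, the slice algebra
has a finite dimensional module $M$ of class $\al$. The complex
$B_\dagger\ot^LM$ has finite dimensional homology and class
$\theta\al$. Taking the trace of $[x,y]$ on it gives
$(\la^b+\xi^b)\cdot\theta\al=0$. Hence $\theta\al$ is proportional to
$t_\xi\al$. The same is true for $\al+\delta_b$. Since
$\theta\delta_b=\delta_b$, this forces $\theta\al=t_\xi\al$. The
positive real roots span $K(G_b)$, so $\theta=t_\xi$. \qed

\section{\bf Proof of Proposition \ref{purity}}

Let $\Sigma\subset\p$ be the support over $\C[\p]$ of
$\bigoplus_{j>0}\Ext^j(B_\xi,\hh_\p)$. This is a finitely generated
left $\hh_\p$-module, so $\Sigma$ is closed. For $u\notin\Sigma$, the
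bimodule $B_{\xi,u}$ is projective, hence invertible. We shall show
that $\Sigma$ is a union of singular hyperplanes, and then that
$\Sigma=\Sigma_\xi$.

\subsection{}
Let $\q$ be the generic point of a component of $\Sigma$, and let $s$
be its codimension. We claim that $s\leq1$. Suppose $s\geq2$.

Let $\hh$ and $B$ be the localizations of $\hh_\p$ and $B_\xi$ at
$\q$, and put $B^*:=\Hom(B,\hh)$. Since $\gr\hh=\hb\ot\C[\p]_\q$, the
ring $\hh$ is Auslander regular; see \cite{Bj} for the facts which
follow. For a finitely generated module $M$, let
$\mathrm j(M):=\min\{i\mid\Ext^i(M,\hh)\neq0\}$ be its grade. This
equals the codimension of the support of $\gr M$. Every subquotient of
$\Ext^i(M,\hh)$ has grade at least $i$. If $M\neq0$ and
$i=\mathrm j(M)$, then $\Ext^i(M,\hh)$ has grade exactly $i$.

Put $E^j:=\Ext^j(B,\hh)$. For $j>0$, this module is killed by a power
of $\q$, and $\gr E^j$ is a subquotient of
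$\Ext^j(\Bb_\xi,\hb)\ot\C[\p]_\q$. By Lemma \ref{shift}(i),
\begin{equation}\label{est1}
\mathrm j(E^j)\geq2j+s\qquad(j>0).
\end{equation}
Away from the closed point of $\Spec\C[\p]_\q$, the module $B$ is
projective, and hence so is $B^*$. Also $B^*$ is the localization of
$B_{-\xi}$, by Lemma \ref{shift}(iii). The same argument, applied to
this left module, gives
\begin{equation}\label{est2}
\mathrm j\big(\Ext^j(B^*,\hh)\big)\geq2j+s\qquad(j>0).
\end{equation}

Let $d$ be the smallest grade of the $E^j$ with $j>0$. It is finite,
since they are not all zero. Suppose it is attained at $j=a$. Consider
the biduality spectral sequence
\begin{equation}\label{bidual}
E_2^{i,-j}=\Ext^i(E^j,\hh)\ \Longrightarrow\ B,
\end{equation}
whose abutment is concentrated in total degree $0$. We work modulo the
Serre subcategory of modules of grade greater than $d$. In the rows
with $j>0$, all terms outside the column $i=d$ then vanish. The term
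$E_2^{d,-a}$ does not vanish. Its total degree $d-a$ is positive by
(\ref{est1}), so it cannot survive. The only differential which can
affect it comes from
$$E_2^{d-a-1,0}=\Ext^{d-a-1}(B^*,\hh).$$
Therefore this module has grade at most $d$. Since $d-a-1>0$, we may
apply (\ref{est2}), and we get $2(d-a-1)+s\leq d$. Together with
(\ref{est1}), this gives
$$2a+s\leq d\leq 2a+2-s.$$
So $s\leq1$, a contradiction. This proves the claim.

\subsection{}
Let $\U$ be a component of $\Sigma$, with function field $F$. Then
$B_\xi\ot F$ is not projective. This is clear if $s=0$. If $s=1$ and
$f$ is the equation of $\U$, then $E^j/fE^j$ embeds in
$\Ext^j(B_\xi\ot F,\hh_\p\ot F)$. It is nonzero whenever $E^j$ is,
because a power of $f$ kills $E^j$.

All our data are defined over a countable field. So $B_{\xi,z}$ is not
projective for very general $z\in\U$, being obtained from the generic
fiber by a field extension. By Lemma \ref{shift}(ii), $\hh_z$ is not
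simple. By Lemma \ref{singular}(ii), $\U$ is a singular hyperplane.

Now let $u\in\U$ be arbitrary. Choose a line $\ell\subset\U$ through
$u$ such that $B_{\xi,z}$ is not projective for very general
$z\in\ell$. Let $\hh_\ell$ and $B_\ell$ be the restrictions to $\ell$.
For some $j>0$, the module $E:=\Ext^j(B_\ell,\hh_\ell)$ is not a
torsion $\C[\ell]$-module. Let $E'$ be its quotient by the torsion.
Since $E'$ is flat over $\C[\ell]$ and $K_0(\hh_\ell)=K(G)$, the class
of the fiber $E'_z$ in $K(G)$ is independent of $z\in\ell$. For very
general $z$, this fiber is the nonzero Harish-Chandra bimodule
$\Ext^j(B_{\xi,z},\hh_z)$. By Lemma \ref{class}, the class is nonzero.
Hence $E'_u\neq0$, and so $E_u\neq0$. But $E_u$ embeds in
$\Ext^j(B_{\xi,u},\hh_u)$. Thus $u\in\Sigma_\xi$, and
$\Sigma=\Sigma_\xi$. \qed

\section{\bf Proof of Proposition \ref{rigid}}

\subsection{}
Fix large elements $\xi_1,\ldots,\xi_l$ which generate $\Xi$. Choose a
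finitely generated ring $R\subset\C$, containing $1/|G|$ and the
$2|G|$-th roots of unity, over which the following are defined: the
representations of $G$, the parameters $u$ and $u'$, the bimodule $P$
with its inverse, the filtered bimodules $B_{\xi_i}$, and in part (ii)
also $B_\xi$. By generic freeness, after localizing $R$ we may assume
that Lemma \ref{shift}(i) holds over its residue fields, for all
values of the parameter. We may also assume that the matrices of our
bimodules are unchanged by reduction.

By the Chebotarev density theorem, the homomorphisms from $R$ onto
prime fields $\F_p$ form a Zariski dense subset of $\Spec R$. Fix one
of them, and extend scalars to $\F:=\overline{\F}_p$. Note that
$p\equiv1$ modulo $2|G|$. Let $S:=\F[[V]]$.

We describe the algebra $\hh_z$ over $\F$, for $z\in\p(\F_p)$. Let $Z$
be its center. For $\eta\in\Spec Z$, let $\hh_\eta$ be the base change
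of $\hh_z$ to the strict henselization of $Z$ at $\eta$. A finite
length $\hh_\eta$-module $M$ has a class $[M]\in K(G)$, given by the
lengths of the $e_\tau M$ over that local ring. The Grothendieck group
$K_\eta$ of such modules has an Euler form, defined by the lengths of
the $\Ext$ groups.

\begin{lemma}\label{modp}
{\rm (i)} We have $Z\cong\F[V]^G$. The algebra $\hh_z$ is a maximal
Cohen--Macaulay $Z$-module, and is Azumaya in codimension $1$.

{\rm (ii)} The classes of finite dimensional modules supported at the
origin span $K(G)\ot\Q$.

{\rm (iii)} Let $\eta_b$ be the generic point of the image of
$V^{G_b}$ in $\Spec Z$. The map $M\mapsto[M]$ identifies $K_{\eta_b}$
with
$$\{p^{n-1}\Ind\al\mid\al\in K(G_b),\ \la^b(z)\cdot\al=0
\text{ in }\F_p\},$$
and the Euler form with the Cartan form in $\al$. At a smooth point of
$\Spec Z$, all classes are multiples of the regular representation.

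{\rm (iv)} The completion $\Lambda$ of $\hh_z$ at the origin is
isomorphic over $S^G$ to $\End_{S\rtimes G}(N)$, for some
$S\rtimes G$-module $N$ which is reflexive over $S$. Moreover,
$\Ext^1_{S\rtimes G}(N,N)=0$.
\end{lemma}

\begin{proof}
First let $z=o$. The Weyl algebra is Azumaya over the Frobenius twist
of $V$, which we identify with $V$ as a $G$-module. This gives (i).
Near the origin it splits equivariantly, as $\End_S(\varpi_V\ot S)$
with $\dim\varpi_V=p^n$; see \cite{BK}. The projective action of $G$
on $\varpi_V$ is linear, since $p\nmid|G|$. So we can take
$N=\varpi_V\ot(S\rtimes G)$. The simple modules at the origin are the
$\varpi_V\ot\tau$. The Brauer character of $\End\varpi_V$ at $g$ is
$p^{\dim V^g}\neq0$, which gives (ii).

Similarly, $\hh_{\eta_b}$ is Morita equivalent to the smash product of
a two dimensional regular local ring with the Kleinian group $G_b$. So
$K_{\eta_b}=K(G_b)$, with the Cartan form as Euler form. The class of
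$\psi\in K(G_b)$ is $p^{n-1}\Ind(\varpi\ot\psi)$, where $\varpi$ is
the $p$-dimensional splitting module for the Weyl algebra of a plane,
normalized to have determinant $1$. If $1\neq\g\in G_b$ has
eigenvalues $\zeta^{\pm1}$, then its eigenvalues on $\varpi$ are
$1,\zeta,\ldots,\zeta^{p-1}$, whose sum is $1$. Thus
$$\varpi\ot\psi=\psi+\frac{p-1}{|G_b|}(\dim\psi)\,\delta_b.$$
This map preserves the Cartan form. Its determinant is $p$, and its
image consists of the $\al$ with $p\mid\dim\al$. Since
$\la^b(o)=\delta_b/|G_b|$, this proves (iii) for $z=o$, the claim at
smooth points being clear.

Any $z\in\p(\F_p)$ is obtained from $o$ by successively adding
elements $\xi_i$. So it suffices to pass from $z$ to $z+\xi_i$. The
tilting bimodule $B:=B_{\xi_i,z}$ induces an isomorphism $a\mapsto a'$
of the centers, characterized by $a'm=ma$ for $m\in B$. Since $\gr B$
is torsion free, $a$ and $a'$ have the same symbol. So $\gr Z$ is the
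same subalgebra of $\hb$ for all $z$, and $\hb$ is maximal
Cohen--Macaulay over it. Hence $\hh_z$ is maximal Cohen--Macaulay over
$Z$. By Lemma \ref{shift}(i), $B$ is invertible in codimension $1$.
This proves (i).

The derived equivalence given by $B$ commutes with flat base change
over the center, and preserves Euler forms. So (ii) and (iii) follow
from Lemma \ref{shift}(iv). For (iv), replace $N$ by the reflexive
hull of $B\ot_{\hh_z}N$. The completed algebra at $z+\xi_i$ maps to
the endomorphism ring of this module. The map is an isomorphism in
codimension $1$ between reflexive $S^G$-modules, hence an isomorphism.

It remains to show that $\Ext^1$ vanishes. The module $N$ is locally
free outside a closed $G$-stable set $Y\subset\Spec S$ of codimension
at least $3$. On the complement of $Y$, equivariant self-extensions of
$N$ are classified by $H^2_Y(\End_SN)^G=H^2_{Y/G}(\Lambda)$. This is
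zero by (i). A splitting extends across $Y$, because $N$ is reflexive.
\end{proof}

\begin{lemma}\label{homotopy}
Let $N$ be as in Lemma \ref{modp}{\rm (iv)}, and let $\phi$ be a
$G$-equivariant $\F$-automorphism of $S$. Then $\phi^*N\cong N$ as
$S\rtimes G$-modules.
\end{lemma}

\begin{proof}
For linear functions $a$, put
$\phi_\varepsilon(a):=(1-\varepsilon)a+\varepsilon\phi(a)$. Let
$C\subset\mathbb A^1$ be the open set of $\varepsilon$ for which the
linear part is invertible; it contains $0$ and $1$. We obtain an
equivariant automorphism of $S_C:=\F[C][[V]]$. Let $\mathcal N$ be the
twist of $N\ot_SS_C$ by this automorphism. Its fibers
$N_\varepsilon=\phi_\varepsilon^*N$ have no self-extensions.

Fix $\varepsilon_0\in C$, and let
$\mathcal N_0:=N_{\varepsilon_0}\ot_SS_C$. By the long exact sequence,
$\varepsilon-\varepsilon_0$ acts surjectively on the finitely
generated $S_C^G$-module
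$\Ext^1_{S_C\rtimes G}(\mathcal N_0,\mathcal N)$. By Nakayama's lemma,
this module is killed by some $f\in S_C^G$ with
$f(\varepsilon_0,0)\neq0$. Hence $f$ times the identity of
$N_{\varepsilon_0}$ lifts to a map $\mathcal N_0\to\mathcal N$. This
map is surjective on the fiber at $\varepsilon_0$, and so on almost
all fibers. A surjection between torsion free modules of the same rank
is bijective. So $N_\varepsilon\cong N_{\varepsilon_0}$ for all but
finitely many $\varepsilon$. Taking $\varepsilon_0=0$ and
$\varepsilon_0=1$ gives the lemma.
\end{proof}

We shall also use the following fact. By purity of the branch locus,
the smooth part of $V/G$ near the image of $v$ has local fundamental
group $G_v$. So any automorphism $\sigma$ of $\F[V]^G$ fixes the
origin, and lifts to an automorphism $\widetilde\sigma$ of $S$ which
normalizes $G$.

\subsection{}
We prove part (i). The reduction of $P$ induces an isomorphism of
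centers, and so permutes $\eta_1$ and $\eta_2$, the only singular
points of codimension $2$. By Lemma \ref{modp}(iii), $[P]$ permutes
the two subspaces $\Ind K(G_b)\ot\Q$. Suppose it exchanges them.
Comparing dimensions, we get $|\Gamma|=2$. Then $\widetilde\sigma$
exchanges the two classes of symplectic reflections, which have $n$
and $n(n-1)$ elements. So $n=2$. After composing $P$ with the
isomorphism which induces $\iota$, we may assume that $[P]$ preserves
both subspaces.

Let $w_b$ be the resulting automorphism of $K(G_b)\ot\Q$. It does not
depend on the homomorphism $R\to\F_p$. By Lemma \ref{modp}(iii), it
preserves the Cartan form, and it maps the index $p$ sublattice
$\{\al\mid\la^b(u)\cdot\al=0\text{ in }\F_p\}$ onto the corresponding
sublattice for $u'$. Using two different primes $p$, we see that
$w_b\in GL(K(G_b))$. Hence $w_b\delta_b=\pm\delta_b$. The sign is $+$,
because a positive multiple of $\Ind\delta_b$ is the class of a
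module, and $P$ takes modules to modules. So $w:=(w_1,w_2)\in\WW$.

The functionals $w_b\la^b(u)$ and $\la^b(u')$ on $K(G_b)\ot\F_p$ have
the same kernel, and both take the value $1$ on $\delta_b$. So they
are equal. This holds on a dense subset of $\Spec R$, whence
$w(u)=u'$. Uniqueness follows from the injectivity of $\Ind$.

\subsection{}
We prove part (ii). Suppose $B:=B_{\xi,u}$ is not invertible. Then
$E:=\Ext^j(B,\hh_u)\neq0$ for some $j>0$. By Lemma \ref{class}, its
class in $K(G)$ is nonzero. We may choose $R$ so that $E$ and its
class are compatible with reduction. From now on we work over $\F$,
and write $\hh:=\hh_u$. By Lemma \ref{modp}(ii), some module supported
at the origin has nonzero Euler pairing with $E$. So the origin lies
in the support of $E$, and $B$ is not projective there.

Let $T:=P^{-1}\ot B$. This is a tilting $\hh$-bimodule which is not
projective at the origin. By Lemma \ref{shift}(iv), $[T]$ is the
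identity on both groups $\Ind K(G_b)$. We shall reach a contradiction
in three steps.

{\bf Step 1}, $T$ is reflexive over $Z$: By Lemma \ref{shift}(i), the
support of $\Ext^j(T,\hh)$ in $\Spec Z$ has codimension at least $2j$.
Let $\eta$ be a point of codimension $2$. There $T$ has projective
dimension at most $1$. By classical tilting theory, the modules killed
by $T\ot-$ and those killed by $\Tor_1(T,-)$ form a torsion pair. A
simple $\hh_\eta$-module $M$ lies in one of these two classes. By
Lemma \ref{modp}(iii), $[T\ot^LM]=[M]$. This class is positive, so $M$
lies in the second class. Thus $T$ is projective, hence invertible, at
$\eta$.

It follows that $\Ext^j(T,\hh)$ has grade at least $j+2$ for all
$j>0$. The spectral sequence (\ref{bidual}) for $T$ now shows that $T$
equals its double dual over $\hh$. So $T$ is the kernel of a map
between free $\hh$-modules, and is reflexive over $Z$.

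{\bf Step 2}, the completion of $T$: Let $\sigma$ be the automorphism
of $Z$ with $\sigma(a)m=ma$ for $m\in T$, and let $\widetilde\sigma$
be a lift to $S$. Let $\widehat T$ be the completion of $T$ at the
origin, and let $N'$ be the reflexive hull of
$\widehat T\ot_\Lambda N$. The natural map
\begin{equation}\label{THom}
\widehat T\longrightarrow\Hom_{S\rtimes G}(N,N')
\end{equation}
is an isomorphism in codimension $1$. By Step 1, it is an isomorphism.

Let $\widetilde\sigma^*N$ be $N$, with the action of $S\rtimes G$
twisted by $\widetilde\sigma$. Both $N'$ and $\widetilde\sigma^*N$ are
modules over the same algebra $\Lambda\ot_{S^G}S$, where $S^G$ maps to
$\Lambda$ through $\sigma$. In codimension $1$, this is a matrix
algebra and both modules are splitting modules. So the homomorphisms
between them form an equivariant reflexive $S$-module of rank one.
Such a module is $S\ot\kappa$ for a character $\kappa$ of $G$.
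Therefore
\begin{equation}\label{twist}
N'\cong\widetilde\sigma^*N\ot\kappa,
\end{equation}
compatibly with the actions of $\Lambda$ and $S\rtimes G$.

{\bf Step 3}, removing the twists: Fix $b\in\{1,2\}$. Since $[T]$
preserves $\Ind K(G_b)$, the map $\sigma$ fixes $\eta_b$. Changing
$\widetilde\sigma$ by an element of $G$, we may assume it preserves
$V^{G_b}$, and so normalizes $G_b$. The reflexive module $N$ is free
at the generic point of $V^{G_b}$. Write its geometric fiber there as
$\bigoplus_\psi\psi\ot M_\psi$, where $\psi$ runs over the irreducible
$G_b$-modules. The nonzero $M_\psi$ are the simple
$\hh_{\eta_b}$-modules. By Lemma \ref{modp}(iii), all $M_\psi$ are
nonzero, and their classes in $K(G)$ are distinct.

By Step 1, the fiber of $N'$ is $\bigoplus_\psi\psi\ot(T\ot M_\psi)$,
and $[T\ot M_\psi]=[M_\psi]$. Comparing with (\ref{twist}), we get
$\widetilde\sigma^*\psi\ot\kappa\cong\psi$ for all $\psi$. Taking
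$\psi$ trivial, we see that $\kappa$ is trivial on $G_b$. The
conjugates of $G_1$ and $G_2$ generate $G$, so $\kappa=1$. Taking
$b=1$, we also see that $\widetilde\sigma$ fixes all irreducible
representations of $\Gamma$.

The linear part $a\in GL(V)$ of $\widetilde\sigma$ induces the same
automorphism of $G$ as $\widetilde\sigma$. It permutes the conjugates
of $G_1$, and hence the $n$ summands $L$ of $V$. Modulo $S_n$, we may
write $a=(a_1,\ldots,a_n)$. Conjugating the transpositions shows that
$a_ia_j^{-1}\in\Gamma$. So modulo $\Gamma^n$ we have
$a=(a_1,\ldots,a_1)$, and $a_1$ preserves the conjugacy classes of
$\Gamma$. A class preserving automorphism of a cyclic, binary dihedral
or binary polyhedral group is inner. Thus, after a further change by
an element of $G$, the automorphism $\widetilde\sigma$ commutes with
$G$.

By (\ref{twist}) and Lemma \ref{homotopy}, $N'\cong N$ as
$S\rtimes G$-modules. By (\ref{THom}), $\widehat T\cong\Lambda$ as a
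right module. This contradiction completes the proof of Proposition
\ref{rigid}. \qed

\begin{remark}
Parts (i) and (iii) of Lemma \ref{modp} also show that Morita
equivalent algebras have the same $n$ and the same $\Gamma$, up to
conjugacy. So nothing is lost by fixing the group in Theorem
\ref{main}.
\end{remark}

\section{\bf Morita classification}

\subsection{}
We say that $w\in\WW$ is \emph{realized} at $u$ if it is the element
attached by Proposition \ref{rigid}(i) to some invertible
$(\hh_{w(u)},\hh_u)$-bimodule. Like admissibility, this property is
stable under composition and inversion. By Lemma \ref{shift}(iv) and
Proposition \ref{rigid}(ii), for large $\xi$ we have:
\begin{equation}\label{realized}
\text{$t_\xi$ is realized at $u$ if and only if $B_{\xi,u}$ is
invertible.}
\end{equation}

Suppose we have a Morita equivalence defined over $\C[\p][1/f]$, which
acts on the parameters by $w\in\WW$. Then $w$ is realized at every $u$
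with $f(u)\neq0$. Indeed, $K_0(\hh_\p[1/f])=K(G)$, so the matrix of
the specialized bimodule is independent of $u$. The corresponding
element of $\WW$ agrees with $w$ on a dense subset of $\p$, and
therefore equals $w$.

\begin{lemma}\label{gan}
Let $g\in\Omega$ and $w\in W$. If $gw$ is admissible at $u$, then it
is realized at $u$.
\end{lemma}

\begin{proof}
Graph automorphisms induce isomorphisms of the algebras
$\A_{n,\la,\nu}$ \cite[Remark 5.4]{Ga}. The map $\nu\mapsto-\nu$ is
induced by twisting with the sign character of $S_n$, and $\iota$ by
an element of the normalizer of $G$ in $Sp(V)$. So $g$ is admissible
and realized everywhere, and we may assume $g=1$.

The hyperplane $\U_{\al,m}$ separates $o$ from $w^{-1}(o)$ exactly
when $w\al$ is negative. Take a reduced expression
$w=s_{i_h}\cdots s_{i_1}$. The positive roots made negative by $w$ are
the $s_{i_1}\cdots s_{i_{j-1}}\epsilon_{i_j}$. So admissibility says
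that $(s_{i_{j-1}}\cdots s_{i_1}\la)_{i_j}+m\nu\neq0$ for all $j$ and
all $|m|\leq n-1$. Under this condition, $F_{i_h}\cdots F_{i_1}$ is an
equivalence over a principal open neighborhood of $u$.
\end{proof}

\begin{lemma}\label{generic}
Let $\U$ be a singular hyperplane, and let $u\in\U$ be very general.
If $\xi$ is large and $t_\xi$ is admissible at $u$, then $t_\xi$ is
realized at $u$.
\end{lemma}

\begin{proof}
Each point of $u+\Xi$ lies on exactly one singular hyperplane, which
is a translate of $\U$. There are two cases.

{\bf Case 1}, $\U=\U_{\al,m}$: Choose $\zeta=(\chi,0)\in\Xi$ with
$\chi\cdot\al<0$. Then $t_{r\zeta}$ is admissible at $u$ for all
$r\geq0$. The hyperplanes $\U+r\zeta$ are distinct. By Proposition
\ref{purity}, $u+r\zeta\notin\Sigma_\xi$ for $r\gg0$, so $t_\xi$ is
realized at $u+r\zeta$. It is also admissible there for $r\gg0$, since
$\U+r\zeta$ is far from $o$. Consequently $t_{-r\zeta}$ is admissible
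at $u+r\zeta+\xi$. The translations $t_{\pm r\zeta}$ lie in $W_1$, so
Lemma \ref{gan} applies to them. Hence
$t_\xi=t_{-r\zeta}t_\xi t_{r\zeta}$ is realized at $u$.

{\bf Case 2}, $\U=\U_{a/b}$: Write $\xi=(\chi,j)$. Admissibility means
that $\nu$ and $\nu+j$ have the same sign. By Lemma \ref{gan}, the
elements of $W_1$ and the map $\nu\mapsto-\nu$ are realized at the
points in question. So it suffices to realize the reflection
$\nu\mapsto1-\nu$ when $\nu<0$.

This reflection is induced by an automorphism of $e\hh_\p e$; see
\cite{EGGO} and \cite[\S6.4]{Lo2}. Let $z$ be $(\la,\nu)$ or
$(\la,1-\nu)$. We claim that $\hh_ze\hh_z=\hh_z$. If not, (L1) applied
to the quotient gives a nonzero finite dimensional module over a slice
algebra, with no $G_v$-invariants. By Lemma \ref{singular}(i), $G_v$
is a product of symmetric groups. By \cite[\S4]{BE}, such a module can
exist only for parameters in the interval $(0,1)$, in our
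normalization. This proves the claim.

The quotient $\hh_\p/\hh_\p e\hh_\p$ is killed by a nonzero
polynomial, because $\hh_\p\ot\C(\p)$ is simple. Since $\la$ is very
general, the claim shows that this polynomial can be chosen nonzero at
both points $z$. Hence the automorphism of $e\hh_\p e$ gives a Morita
equivalence over a principal open neighborhood of $u$.
\end{proof}

\subsection{}
We now prove a more precise form of Theorem \ref{main}.

\begin{theorem}\label{precise}
An element $w\in\WW$ is realized at $u\in\p$ if and only if it is
admissible at $u$. In particular, for large $\xi$, the shift bimodule
$B_{\xi,u}$ is invertible if and only if no singular hyperplane
through $u$ separates $o$ from $o-\xi$.
\end{theorem}

\begin{proof}
{\bf Step 1}: \emph{If $\xi$ is large and $t_\xi$ is admissible at
$u$, then it is realized at $u$.}

Otherwise $u\in\Sigma_\xi$. By Proposition \ref{purity}, there is a
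singular hyperplane $\U$ with $u\in\U\subset\Sigma_\xi$. It does not
separate $o$ from $o-\xi$. So $t_\xi$ is admissible at a very general
point of $\U$. This contradicts Lemma \ref{generic} and
(\ref{realized}).

{\bf Step 2}: \emph{For any $u$ and $w$, there is a large $\xi$ such
that $t_\xi w$ is admissible and realized at $u$.}

For each singular hyperplane through $u$, choose a real equation $f$
with $f(o)>0$. The linear parts of these $f$ are all negative on
$\mathrm{Re}(u)-o$. So we can choose $\xi_0\in\Xi$ on which they are
all negative, such that $\xi_0$ and its image under the linear part of
$w$ are regular. For $r\gg0$, the translation $t_{r\xi_0}$ is
admissible at $u$, and realized by Step 1.

Write $w=t_\zeta gw_0$ with $g\in\Omega$ and $w_0\in W$. As $r$ grows,
the singular hyperplanes through $u+r\xi_0$ move arbitrarily far from
$o$. So $gw_0$ is admissible at $u+r\xi_0$ for $r\gg0$, and realized
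there by Lemma \ref{gan}. Finally, $gw_0t_{r\xi_0}=t_\xi w$, where
$\xi$ is large for $r\gg0$.

{\bf Step 3}: \emph{If $w$ is admissible at $u$, then it is realized
at $u$.}

Take $\xi$ as in Step 2. Then $t_\xi=(t_\xi w)w^{-1}$ is admissible at
$w(u)$, so it is realized there by Step 1. Hence $w$ is realized at
$u$.

{\bf Step 4}: \emph{If $\xi$ is large and $t_\xi$ is realized at $u$,
then it is admissible at $u$.}

Suppose a singular hyperplane $\U\ni u$ separates $o$ from $o-\xi$.
Since $u\notin\Sigma_\xi$ and $\Sigma_\xi$ is closed, $t_\xi$ is
realized at a very general point $z\in\U$. The points of $z+\Xi$ fall
into two classes, according to the side on which $o$ lies of the
singular hyperplane through the point. Translations within a class are
admissible, hence realized, and $t_\xi$ connects the two classes. So
every translation is realized at every point of $z+\Xi$.

Choose a regular $\zeta$ which is not parallel to $\U$, and let $X$ be
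the resolution on which it is ample. Put $z^\pm:=z\pm r\zeta$, with
$r\gg0$. By (\ref{realized}), the $(\hh_{z^+},\hh_{z^-})$-bimodule
$B:=B_{2r\zeta,z^-}$ is invertible. We show that it is simple,
adapting an argument from \cite[\S3.2]{Lo4}.

On a conical symplectic resolution, the global sections functor
becomes an equivalence after the quantization parameter is shifted by
a sufficiently large multiple of an ample class (\cite{BPW},
\cite[\S3.2]{Lo4}). Passing to the opposite quantization negates the
parameter. So this result applies, for $r\gg0$, to the quantization
$\D_{z^+}\boxtimes\D_{z^-}^{\mathrm{op}}$ of $X\times X$. The
specialization of $\D_{2r\zeta}$ is a module over this sheaf. It is
simple, because it is supported with multiplicity one on the diagonal,
which is an irreducible Lagrangian. Hence its space of sections $eBe$
is a simple bimodule.

A fixed nonzero polynomial lies in $\hh_\p e\hh_\p$. For $r\gg0$, it
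does not vanish identically on $\U\pm r\zeta$, and so it is nonzero at
$z^\pm$. Thus $B$ is a simple bimodule. As $B$ is invertible,
$\hh_{z^-}$ is a simple algebra. But $z^-$ is a very general point of
a singular hyperplane. This contradicts Lemma \ref{singular}(ii).

{\bf Step 5}: \emph{If $w$ is realized at $u$, then it is admissible
at $u$.}

By Step 2, there is a large $\xi$ such that $t_\xi w^{-1}$ is
admissible and realized at $w(u)$. Then $t_\xi$ is realized at $u$, so
it is admissible at $u$ by Step 4. Hence
$w=(t_\xi w^{-1})^{-1}t_\xi$ is admissible at $u$.

The last assertion of the theorem follows from (\ref{realized}).
\end{proof}

Every Morita equivalence is given by an invertible bimodule. So
Theorem \ref{main} follows from Proposition \ref{rigid}(i) and Theorem
\ref{precise}.

\subsection{}
For $u\in\p$, the singular hyperplanes through $u$ cut the real points
of $\p$ into finitely many open chambers. The stabilizer $\WW_u$
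permutes these chambers.

\begin{corollary}\label{chambers}
Assign to $\hh_{w(u)}$ the chamber containing $w^{-1}(o)$. This gives
a bijection from the Morita classes of algebras with parameter in
$\WW u$ to the $\WW_u$-orbits of chambers. In particular, if $u$ lies
on no singular hyperplane, then $\hh_{u'}$ is Morita equivalent to
$\hh_u$ if and only if $u'\in\WW u$.
\end{corollary}

\begin{proof}
The elements taking $w(u)$ to $w'(u)$ are the $w'hw^{-1}$ with
$h\in\WW_u$. Such an element is admissible at $w(u)$ if and only if
$w^{-1}(o)$ and $h^{-1}w'^{-1}(o)$ lie in the same chamber. Every
chamber is an open cone, so it contains a point of $o+\Xi$.
\end{proof}

\begin{example}
Let $u$ be a very general point of $\U_{\epsilon_i,m}$, with $m\neq0$.
There are two chambers, and $\WW_u$ is trivial. So the orbit of $u$
contains exactly two Morita classes, represented by $u$ and $s_i(u)$.
Thus the genericity hypothesis in \cite[Theorem 5.1]{Ga} cannot be
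removed, even if $F_i$ is replaced by some other functor.

Next, let $n\geq3$, and let $\la$ be very general. Then
$\hh_{(\la,1/3)}$ is Morita equivalent to $\hh_{(\la,4/3)}$. It is not
Morita equivalent to $\hh_{(\la,-2/3)}$, although the two algebras are
derived equivalent.
\end{example}

{\footnotesize
\begin{thebibliography}{EGGO}

\bibitem[BE]{BE} R. Bezrukavnikov, P. Etingof,
{\it Parabolic induction and restriction functors for rational
Cherednik algebras}, Selecta Math. {\bf 14} (2009),
{\tt arXiv:0803.3639}.

\bibitem[BEG1]{BEG1} Y. Berest, P. Etingof, V. Ginzburg,
{\it Cherednik algebras and differential operators on
quasi-invariants}, Duke Math. J. {\bf 118} (2003), 279--337.

\bibitem[BEG2]{BEG2} Y. Berest, P. Etingof, V. Ginzburg,
{\it Morita equivalence of Cherednik algebras},
J. Reine Angew. Math. {\bf 568} (2004), 81--98.

\bibitem[BEG3]{BEG3} Y. Berest, P. Etingof, V. Ginzburg,
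{\it Finite-dimensional representations of rational Cherednik
algebras}, Int. Math. Res. Not. (2003), no. 19.

\bibitem[Bj]{Bj} J.-E. Bj\"ork,
{\it The Auslander condition on Noetherian rings},
Lecture Notes in Math. {\bf 1404}, Springer, 1989.

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin,
{\it McKay equivalence for symplectic resolutions of quotient
singularities}, Proc. Steklov Inst. Math. {\bf 246} (2004).

\bibitem[BKK]{BKK} A. Belov-Kanel, M. Kontsevich,
{\it Automorphisms of the Weyl algebra},
Lett. Math. Phys. {\bf 74} (2005).

\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev,
{\it Etingof's conjecture for quantized quiver varieties},
Invent. Math. {\bf 223} (2021), {\tt arXiv:1309.1716}.

\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster,
{\it Quantizations of conical symplectic resolutions I: local and
global structure}, Ast\'erisque {\bf 384} (2016).

\bibitem[CBH]{CBH} W. Crawley-Boevey, M.P. Holland,
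{\it Noncommutative deformations of Kleinian singularities},
Duke Math. J. {\bf 92} (1998), 605--635.

\bibitem[EG]{EG} P. Etingof, V. Ginzburg,
{\it Symplectic reflection algebras, Calogero-Moser space, and
deformed Harish-Chandra homomorphism},
Invent. Math. {\bf 147} (2002), 243--348.

\bibitem[EGGO]{EGGO} P. Etingof, W.L. Gan, V. Ginzburg, A. Oblomkov,
{\it Harish-Chandra homomorphisms and symplectic reflection algebras
for wreath-products}, Publ. Math. IH\'ES {\bf 105} (2007),
{\tt math/0511489}.

\bibitem[Et]{Et} P. Etingof,
{\it Symplectic reflection algebras and affine Lie algebras},
Mosc. Math. J. {\bf 12} (2012), {\tt arXiv:1011.4584}.

\bibitem[Ga]{Ga} W.L. Gan,
{\it Reflection functors and symplectic reflection algebras for wreath
products}, Adv. Math. {\bf 205} (2006), {\tt math/0502035}.

\bibitem[GG]{GG} W.L. Gan, V. Ginzburg,
{\it Deformed preprojective algebras and symplectic reflection
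algebras for wreath products}, J. Algebra {\bf 283} (2005), 350--363.

\bibitem[GL]{GL} I. Gordon, I. Losev,
{\it On category $\mathcal O$ for cyclotomic rational Cherednik
algebras}, J. Eur. Math. Soc. {\bf 16} (2014), {\tt arXiv:1109.2315}.

\bibitem[Ho]{Ho} T.J. Hodges,
{\it Morita equivalence of primitive factors of $U(\mathfrak{sl}(2))$},
Contemp. Math. {\bf 139} (1992).

\bibitem[Lo1]{Lo1} I. Losev,
{\it Completions of symplectic reflection algebras},
Selecta Math. {\bf 18} (2012), {\tt arXiv:1001.0239}.

\bibitem[Lo2]{Lo2} I. Losev,
{\it Isomorphisms of quantizations via quantization of resolutions},
Adv. Math. {\bf 231} (2012), {\tt arXiv:1010.3182}.

\bibitem[Lo3]{Lo3} I. Losev, {\it On Procesi bundles},
Math. Ann. {\bf 359} (2014), {\tt arXiv:1303.4617}.

\bibitem[Lo4]{Lo4} I. Losev,
{\it Derived equivalences for symplectic reflection algebras},
Int. Math. Res. Not. (2021), {\tt arXiv:1704.05144}.

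\bibitem[Lo5]{Lo5} I. Losev,
{\it Localization theorems for quantized symplectic resolutions},
{\tt arXiv:2103.11193}.

\bibitem[Ti]{Ti} A. Tikaradze,
{\it Morita equivalence problem for symplectic reflection algebras},
{\tt arXiv:2404.03811}.

\end{thebibliography}}

\end{document}
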